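\documentclass[reqno,oneside]{amsart}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\heading}[1]{\medskip\begin{center}\textsc{#1}\end{center}\smallskip}

\begin{document}

\title[Large-lifetime cycles in random clique complexes]{LARGE-LIFETIME CYCLES IN RANDOM CLIQUE COMPLEXES:\\ SHARP BIRTH THRESHOLD AND POISSON LIMIT}
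\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Vietoris--Rips filtration of $n$ points with independent random distances, also called the random clique filtration, is a basic null model for persistent homology. We determine the asymptotic law of its largest multiplicative lifetimes in every degree $k$. First, for $k\ge2$ and over every field, we prove that large $k$-cycles are born at the sharp threshold $np^k=c_k$, where $c_k$ is the Linial--Peled constant. Below this threshold the homology is spanned by a Poisson number of cross-polytopes. Within a window of width $O(\log^{-2}n)$ around it, a positive fraction of all $k$-simplices enters cycles. Second, with rational coefficients and without any bound on the deathtime, we prove that the explicitly normalized large lifetimes converge to a Poisson point process. Thus the largest lifetime obeys a law of large numbers with Gumbel fluctuations, which settles two conjectures of Ababneh and Kahle.

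\medskip
\noindent\textbf{Keywords:} Random clique complexes, Vietoris--Rips filtration, persistent homology, largest lifetime, sharp threshold, Poisson approximation.

\medskip
\noindent\textbf{MSC Classification:} 05C80, 55N31, 55U10, 60F05, 60G70.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Persistent homology assigns a birthtime and a deathtime to each topological feature of a dataset, and a large ratio of the two is read as evidence of structure. To turn this reading into a test, one has to know how large the ratio can be in pure noise. This calls for an extreme value theory of lifetimes.

For Poisson points in a fixed Euclidean dimension, the order of the largest multiplicative lifetime was found in \cite{BKS}, and a law of large numbers for the \v Cech filtration was recently proved in \cite{BS26}. Additive lifetimes of cavities were treated in \cite{CH}. The starting point of the present work is the paper \cite{HLO} of Hirsch, Lundbye and Otto. They prove Poisson approximation of large-lifetime cycles for loops in the plane, and for certain other dimensions and degrees when the deathtime is confined to a sparse regime. Their lifetime thresholds are defined implicitly. One would like a theory that covers all degrees, needs no bound on the deathtime, and has explicit thresholds.

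We develop such a theory for the other standard null model, in which the pairwise distances are independent. Its Vietoris--Rips filtration is the process $(X_p)_{0\le p\le1}$ of clique complexes of the Erd\H os--R\'enyi graph \cite{K09}. This model describes random geometric graphs in very high dimension \cite{BDER}, and it serves as a null hypothesis for correlation data in neuroscience \cite{GPCI}. Ababneh and Kahle \cite{AK} showed that its largest lifetime in degree $k$ lies roughly between $n^{1/(k(k+1))}$ and $n^{1/(k(k+1))}(\log n)^{1/(k+1)}$. They conjectured that the second expression is the true order, and that the largest lifetime divided by it converges in law.

The main obstacle is to determine when cycles are born, which happens when $c=np^k$ is of constant order. For Linial--Meshulam complexes, whose top simplices are independent, the threshold is an explicit constant $c_k$, by work of Aronshtam and Linial \cite{AL} and Linial and Peled \cite{LP}. For clique complexes with $k\ge2$, Kahle \cite{K14} showed that homology is present when $c>k+1$. Kanazawa \cite{Kan} proved a law of large numbers for the real Betti number, whose limit is positive exactly when $c>c_k$; see \cite{HK} for persistent Betti numbers. Such a law does not exclude large cycles below $c_k$, and a single large cycle could produce the largest lifetime. Newman \cite{New} excluded them for very small $c$, namely $c<1/4096$ when $k=2$, whereas $c_2\approx2.754$. He raised the question of the true threshold and singled out the counting of cores as the difficulty. Our results are as follows.

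\begin{enumerate}
\item For every $k\ge2$ and every field, $c_k$ is the sharp birth threshold. Below it, the homology is spanned by cross-polytopes. At $c_k$, the fraction of $k$-simplices that lie in cycles jumps to an explicit positive value.
\item For every $k\ge1$ and rational coefficients, the large lifetimes converge to a Poisson point process after an explicit normalization.
\item The largest lifetime has the order conjectured in \cite{AK}. The conjectured limit law exists and turns out to be a point mass, which we compute. The fluctuations around it are Gumbel.
\end{enumerate}

A clique complex is harder to handle than a Linial--Meshulam complex because it has little randomness: for $k\ge3$, the $k$-simplices far outnumber the independent edges. We use two arguments to get around this. The first adapts the pinning method for sparse random matrices \cite{ACGM,CEGHR}. We pin vertices instead of coordinates, and observe that the effect of one vertex on the rest of the complex is dominated by pinning its neighborhood, which is a fresh random set. This gives the dimension of the cycle space with a quantitative error. The second argument replaces the counting of cores from \cite{ALLM}. It shows that a large core of low density contains a large pseudomanifold piece, and is therefore destroyed by a slight thinning of the edges.

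Section \ref{sec:1} fixes the notation and Section \ref{sec:2} states the theorems. Section \ref{sec:3} bounds the dimension of the cycle space. The birth threshold is established in Section \ref{sec:4} and the Poisson limit in Section \ref{sec:5}. Section \ref{sec:6} gives examples.

\section{Preliminaries}\label{sec:1}

The degree $k\ge1$ is fixed and limits are taken as $n\to\infty$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$.

\heading{The random clique filtration}

Give the edges of the complete graph on $n$ vertices independent labels, uniform on $[0,1]$. Let $G_p$ be the graph of edges with label at most $p$, and let $X_p$ be the simplicial complex of its cliques. We identify simplices with their vertex sets and write $\tau+v$ and $\sigma-v$ for adding and removing a vertex. The $(k-1)$-simplices are called \emph{ridges}. A $k$-simplex is \emph{isolated} if it lies in no $(k+1)$-simplex. For a complex $Y$, let $Y[A]$ and $Y-A$ be the subcomplexes induced by a vertex set $A$ and by its complement. We put
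\[
c=np^k,\qquad F=\frac{n^kp^{\binom k2}}{k!}.
\]
When $c$ is of constant order, the expected numbers of simplices of dimensions $k-1$, $k$ and $k+1$ are $(1+O(1/n))F$, $(1+O(1/n))cF/(k+1)$ and $O(pF)$.

The \emph{cross-polytope} $\Diamond_k$ is the clique complex of the complete $(k+1)$-partite graph with parts of size two. It is a $k$-sphere with $2k+2$ vertices and $k(2k+2)$ edges.

\heading{Cycles and lifetimes}

Fix a field of coefficients. Let $Z(Y)$ be the space of $k$-chains of $Y$ with zero boundary, which we call \emph{cycles}. The \emph{support} $\mc S(Y)$ is the set of $k$-simplices that have a nonzero coefficient in some cycle, and $\mc S_p=\mc S(X_p)$. Deleting a set of $k$-simplices lowers $\dim Z(Y)$ by at most the number of deleted members of $\mc S(Y)$.

The persistent homology $(H_k(X_p))_p$ decomposes into \emph{bars} $[b,d)$, with birthtime $b$, deathtime $d$ and multiplicative \emph{lifetime} $d/b$. The number $\beta(s,t)$ of bars with $b\le s$ and $d>t$, for $s\le t$, is the rank of $H_k(X_s)\to H_k(X_t)$.

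\heading{The critical constant}

Let $\psi(\lambda)=1-(1+\lambda)e^{-\lambda}$ be the probability that a Poisson variable of mean $\lambda$ is at least $2$. Set $c_1=1$, and for $k\ge2$ define
\begin{equation}\label{eq:ck}
\phi_c(\lambda)=\frac{c}{k+1}(1-e^{-\lambda})^{k+1}-\psi(\lambda),\quad
\Phi(c)=\sup_{\lambda\ge0}\phi_c(\lambda),\quad
c_k=\min_{\lambda>0}\frac{(k+1)\psi(\lambda)}{(1-e^{-\lambda})^{k+1}}.
\end{equation}
The minimum exists because the ratio tends to infinity at $0$ and approaches $k+1$ from below at infinity. The function $\Phi$ is nondecreasing and Lipschitz, and it vanishes exactly for $c\le c_k$.

Let $a(c)$ be the largest solution of $a=1-e^{-ca^k}$. The derivative $\phi_c'(\lambda)$ has the sign of $c-g(\lambda)$, where $g(\lambda)=\lambda/(1-e^{-\lambda})^k$. The function $g$ decreases while $e^\lambda-1<k\lambda$ and increases afterwards. For $c\ge c_k$, the function $\phi_c$ has a positive maximizer. This must be the larger of two distinct roots of $g=c$, namely $\lambda=ca(c)^k$. Hence $a$ and $\Phi$ are smooth on $[c_k,\infty)$, where
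\begin{equation}\label{eq:Phi}
\Phi(c)=\frac{c\,a(c)^{k+1}}{k+1}-\psi\big(ca(c)^k\big),\qquad \Phi'(c)=\frac{a(c)^{k+1}}{k+1}>0.
\end{equation}
The map $a\mapsto1-e^{-ca^k}$ has derivative $k\lambda/(e^\lambda-1)<1$ at $a(c)$. So the iterates
\begin{equation}\label{eq:iter}
a_0=1,\qquad a_{j+1}=1-e^{-ca_j^k}
\end{equation}
decrease to $a(c)$ geometrically fast, uniformly on compact subsets of $[c_k,\infty)$.

\heading{Results from the literature}

Besides standard inequalities for random graphs \cite{JLR}, we use the following four results.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $np^{k+1}\ge(k+2)\log n$, then $H_k(X_p;\Q)=0$ w.h.p.\ \cite[Theorem 1.1]{K14}.
\item\label{T2} Let $Y$ be a finite pure $(k+1)$-dimensional complex. Suppose that the link of each $(k-1)$-simplex is a connected graph whose normalized Laplacian has spectral gap larger than $k/(k+1)$. Then $H_k(Y;\Q)=0$ \cite{Gar,BaSw}.
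\item\label{T3} For $r,\e>0$ there is $C$ such that, whenever $D\ge\max(Nt,\e\log N)$, the adjacency matrix $A$ of $G(N,t)$ satisfies $\|A-\E A\|\le C\sqrt D$ with probability at least $1-N^{-r}$ \cite[Theorem 5.2]{LR}.
\item\label{T4} Let $np=1+\e$ with $\e\to0$ and $\e^3n\to\infty$. Then w.h.p.\ the cycle space of $G_p$ has dimension $(\frac23+o(1))\e^3n$, and the $2$-core has $(2+o(1))\e^2n$ edges; see \cite{Luc} and \cite[Chapter 5]{JLR}.
\end{enumerate}

\section{Main results}\label{sec:2}

\subsection{The birth threshold}

\begin{theorem}[\textbf{``Sharp birth threshold''}]\label{thm:birth}
Let $k\ge2$ and take coefficients in any field.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With high probability, for all $p$ with $np^k\le c_k-\log^{-2}n$, the space $H_k(X_p)$ is spanned by copies of $\Diamond_k$. If $np^k=c<c_k$ is fixed, then $\dim H_k(X_p)$ converges in distribution to a Poisson variable with mean $c^{2k+2}/(2^{k+1}(k+1)!)$.
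\item Suppose that $c=np^k$ is bounded and $c\ge c_k+\log^{-2}n$. Then $H_k(X_p)\ne0$ w.h.p., and in probability
\[
\frac{\dim H_k(X_p)}F-\Phi(c)\longrightarrow0,\qquad
\frac{|\mc S_p|}F-\frac{c\,a(c)^{k+1}}{k+1}\longrightarrow0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[\emph{Concerning Theorem \ref{thm:birth}}]\
\begin{enumerate}
\item \emph{Proof:} Below $c_k$, pinning shows that the cycle space has small dimension, and hence that its support has low density. The support is a core. We show that, after a slight thinning, only bounded pieces of such a core can carry cycles. Above $c_k$, the pinning bound matches the lower bound obtained by peeling as in \cite{AL}, and the size of the support is read off from the derivative of $\Phi$.
\item \emph{Earlier cases:} The Poisson law in (i) is due to Newman \cite{New} when $c^{1/k}<2^{-2k-1}/k$. For fixed $c$ and real coefficients, the first limit in (ii) is due to Kanazawa \cite{Kan}.
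\item \emph{Window:} Shifting a birthtime by a factor $1+\Theta(1/\log n)$ changes the limit in the next theorem. This is why the threshold has to be located with precision $o(1/\log n)$.
\end{enumerate}
\end{remark}

\subsection{Large lifetimes}

Define the critical time $p_*=(c_k/n)^{1/k}$ and
\[
\nu_n=\begin{cases}n/\log^2n,&k=1,\\[0.5ex] a(c_k)^{k+1}(c_kn)^{(k+1)/2}/(k+1)!,&k\ge2,\end{cases}
\qquad
\Psi_n(\ell)=n(p_*\ell)^{k+1}-\log\nu_n.
\]

\begin{theorem}[\textbf{``Lifetimes $\to$ Poisson''}]\label{thm:poisson}
Let $k\ge1$ and take rational coefficients. Then the point process
\[
\xi_n=\sum_{\text{bars }[b,d)}\delta\{\Psi_n(d/b)\}
\]
converges in distribution, in the vague topology on $(-\infty,\infty]$, to a Poisson point process with intensity function $x\mapsto e^{-x}$.
\end{theorem}

Let $M_{k,n}$ be the largest lifetime in degree $k$. The event $\Psi_n(M_{k,n})\le x$ means that $\xi_n$ has no point in $(x,\infty]$. Since $\log\nu_n\sim\frac{k+1}2\log n$, we obtain the following.

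\begin{corollary}[\textbf{``Largest lifetime $\to$ Gumbel''}]\label{cor:gumbel}
For every $k\ge1$ and $x\in\R$, we have $\P(\Psi_n(M_{k,n})\le x)\to\exp(-e^{-x})$. In particular, in probability,
\[
\frac{M_{k,n}}{n^{1/(k(k+1))}(\log n)^{1/(k+1)}}\longrightarrow\Big(\frac{k+1}2\Big)^{1/(k+1)}c_k^{-1/k}.
\]
\end{corollary}

\begin{remark}[\emph{Concerning Theorem \ref{thm:poisson}}]\
\begin{enumerate}
\item \emph{Proof:} Just after time $p_*$, the support has size of order $\nu_n$. A cycle born then survives for a very long time only if one of its simplices stays isolated. These events are asymptotically independent.
\item \emph{Conjectures:} Corollary \ref{cor:gumbel} proves \cite[Conjecture 5.1]{AK}. It also proves the convergence in law to a positive limit predicted in \cite[Conjecture 5.2]{AK}, but the limit is a point mass and does not spread over a half-line. The cross-polytopes are born at random multiples of $n^{-1/k}$, but they die too early to matter.
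\item \emph{Coefficients:} We prove Theorem \ref{thm:poisson} over $\Q$, which is the setting of \cite{AK}. Characteristic zero is used only through \ref{T1} and \ref{T2}. We do not obtain a rate of convergence.
\end{enumerate}
\end{remark}

\section{The dimension of the cycle space}\label{sec:3}

Throughout this section $k\ge2$, the field is arbitrary, and $c=np^k$ lies in a compact subset of $(0,\infty)$. Put $\theta=p^{1/(2k+2)}$. For $q\in[0,1]$, let $Y$ be obtained from the $k$-skeleton of $X_p$ by keeping each $k$-simplex independently with probability $q$.

\begin{proposition}[Upper bound]\label{prop:upper}
Uniformly in $q$, we have $\E\dim Z(Y)\le F\big(\Phi(qc)+O(\theta)\big)$.
\end{proposition}

It suffices to prove this when the number of vertices is Poisson with mean $n$, which we assume in this section. Indeed, $\dim Z(Y)$ does not decrease when vertices are added. A Poisson variable of mean $n+n^{2/3}$ exceeds $n$ with probability $1-O(n^{-1/3})$, and this change of $n$ alters $c$ and $F$ by factors $1+O(\theta)$. By Mecke's formula, the expected number of ridges with a given property is then $F$ times the probability that a \emph{planted} ridge, on $k$ additional vertices, has it. The same holds for the $k$-simplices of $X_p$, with $cF/(k+1)$ in place of $F$.

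\subsection{Pinned vertices and frozen ridges}

Given a set $\Pi$ of \emph{pinned} vertices, call a ridge pinned if it meets $\Pi$. Write $\equiv$ for equality of $(k-1)$-chains modulo pinned ridges. Let $[\tau]$ be the class of a ridge $\tau$ modulo pinned ridges and boundaries of $k$-chains of the complex under consideration. We call $\tau$ \emph{frozen} if $[\tau]=0$, that is, if $\partial x\equiv\tau$ for some $k$-chain $x$.

The \emph{state} of $\tau$ is the symbol $\top$ if $\tau$ is frozen. Otherwise it is the set of ridges $\tau'$ for which $[\tau']$ is a nonzero multiple of $[\tau]$. Order the states by inclusion, with $\top$ largest. The state can only increase when pins or simplices are added.

A \emph{$p$-random set} contains each vertex independently with probability $p$. Let $\Pi_j$ be the union of the first $j$ members of a sequence of independent $p$-random sets. Let $J$ be independent and uniform on $\{1,\dots,\lceil\theta/p\rceil\}$. From now on $\Pi=\Pi_J$, so that a vertex is pinned with probability $O(\theta)$.

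\begin{lemma}[Stability]\label{lem:stable}
For any deterministic finite complex, any ridge $\tau$ in it, and any $m\ge1$, the states of $\tau$ under $\Pi_J$ and $\Pi_{J+m}$ differ with probability $O(m\theta)$. The implied constant does not depend on the complex.
\end{lemma}

Let $U$ be a set of vertices disjoint from a ridge $\tau$, and let $N(U)$ be the set of vertices with a neighbor in $U$. We call $(\tau,U)$ \emph{stable} if the state of $\tau$ in $Y-U$ is the same for the pin sets $\Pi$ and $\Pi\cup(N(U)\setminus\tau)$.

\begin{lemma}[Removing vertices]\label{lem:remove}
Let $(\tau,U)$ be stable, and suppose that exactly one vertex $u\in U$ is adjacent to all of $\tau$. Let $x$ be a $k$-chain of $Y$ with nonzero coefficient on $\tau+u$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\partial x\equiv0$, or $\partial x\equiv\tau'$ for a ridge $\tau'$ that meets $U$, then $\tau$ is frozen in $Y-U$.
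\item If $\partial x\equiv0$, or $\partial x\equiv\tau'$ for any ridge $\tau'$, then $\tau$ is frozen in $Y$.
\end{enumerate}
\end{lemma}

Let $\sigma=\{v_0,\dots,v_k\}$ be a $k$-simplex of $X_p$, with ridges $\tau_i=\sigma-v_i$. Let $W_i$ be the set of common neighbors of $\tau_i$ other than $v_i$, and let $T=\sigma\cup W_0\cup\dots\cup W_k$. We call $\sigma$ \emph{regular} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item No vertex of $\sigma$ is pinned.
\item For each $w\in W_i$, the neighbors of $w$ in $T$ are exactly the vertices of $\tau_i$.
\item All pairs $(\tau_i,\{v_i\})$ are stable.
\item All pairs $(\tau',T\setminus\tau')$ are stable, where $\tau'=\tau_i+w-u$ with $w\in W_i$ and $u\in\tau_i$.
\end{enumerate}

\begin{lemma}[Irregular simplices]\label{lem:irregular}
The expected number of irregular $k$-simplices is $O(\theta F)$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:upper}}

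Say that a common neighbor $w$ of a ridge $\tau$ \emph{freezes $\tau$ over} a vertex set $B$ if $\tau$ is frozen in $Y[B\cup\tau\cup\{w\}]$. Let $B_\tau$ consist of the vertices outside $\tau$ that are not common neighbors of $\tau$. Let $B_\sigma$ be the complement of the set $T$ above.

An unpinned ridge $\tau$ is \emph{doubly frozen} if at least two of its common neighbors freeze it over $B_\tau$. A regular $k$-simplex $\sigma$ of $Y$ is \emph{saturated} if, for each $i$, some $w\in W_i$ freezes $\tau_i$ over $B_\sigma$. We first prove the deterministic inequality
\begin{equation}\label{eq:count}
\dim Z(Y)\le\#\{\text{irregular }\sigma\}+\#\{\text{saturated }\sigma\}-\#\{\text{doubly frozen }\tau\},
\end{equation}
and then take expectations.

\smallskip\noindent\emph{Counting:}
Let $\mc A$ be the set of unpinned ridges that are frozen in $Y$. Let $K$ be the space of $k$-chains of $Y$ whose boundary is congruent to a combination of members of $\mc A$. Then $\dim K\ge\dim Z(Y)+|\mc A|$. The space $K$ is spanned by chains $x$ with $\partial x\equiv0$ or $\partial x\equiv\tau'\in\mc A$. By (R3) and Lemma \ref{lem:remove}(b), a regular simplex that occurs in such a chain has all its ridges in $\mc A$. Hence
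\begin{equation}\label{eq:K}
\dim Z(Y)+|\mc A|\le\#\{\text{irregular }\sigma\}+\#\{\text{regular }\sigma\in Y\text{ with all ridges in }\mc A\}.
\end{equation}

Let $\sigma$ be counted by the last term. Suppose that a chain $x$ with $\partial x\equiv\tau_i$ has a nonzero coefficient on $\tau_i+w$ for some $w\in W_i$. Consider a ridge $\tau'=\tau_i+w-u$ with $u\in\tau_i$. By (R2), $u$ is the only common neighbor of $\tau'$ in $T\setminus\tau'$. By (R4) and Lemma \ref{lem:remove}(a), $\tau'$ is frozen in $Y[B_\sigma\cup\tau']$. This holds for all ridges of $\tau_i+w$ other than $\tau_i$, so $w$ freezes $\tau_i$ over $B_\sigma$.

Therefore, if $\sigma$ is not saturated, it has a ridge $\tau_i\in\mc A$ with the following property: in every chain $x$ with $\partial x\equiv\tau_i$, the only simplex containing $\tau_i$ is $\sigma$. Such a ridge determines $\sigma$ and is not doubly frozen. All doubly frozen ridges belong to $\mc A$. So the number of unsaturated simplices in the last term of \eqref{eq:K} is at most $|\mc A|-\#\{\text{doubly frozen }\tau\}$, and \eqref{eq:count} follows.

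\smallskip\noindent\emph{Doubly frozen ridges:}
Plant a ridge $\tau$. Let the environment $\mc H$ consist of $J$ and of the complex $Y[B_\tau\cup\tau]$ with its pins. The number of common neighbors of $\tau$ is Poisson with mean $c$ and independent of $\mc H$. Given $\mc H$, they freeze $\tau$ over $B_\tau$ independently and with the same probability, because the edges, pins and retention variables involved are disjoint. The number of freezing neighbors is thus conditionally Poisson, with a mean $\lambda(\mc H)\in[0,c]$. Hence
\begin{equation}\label{eq:double}
\E\#\{\text{doubly frozen }\tau\}\ge F\big(\E\psi(\lambda(\mc H))-O(\theta)\big).
\end{equation}

\smallskip\noindent\emph{Saturated simplices:}
Plant a $k$-simplex $\sigma$. Let $\mc H_i$ consist of $J$ and of the complex $Y[B_\sigma\cup\tau_i]$ with its pins. The numbers of vertices outside $\sigma$ whose neighborhood in $\sigma$ is exactly $\tau_i$ are independent Poisson variables with mean $c(1-p)$. Given $\mc H_0,\dots,\mc H_k$, the numbers of those that freeze $\tau_i$ over $B_\sigma$ are independent and Poisson with means $(1-p)\lambda(\mc H_i)$, for the same function $\lambda$. The event $\sigma\in Y$ is independent of all this. By the inequality of arithmetic and geometric means,
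\[
\P(\sigma\text{ is saturated})\le q\,\E\prod_{i=0}^k\big(1-e^{-\lambda(\mc H_i)}\big)\le q\,\E\big(1-e^{-\lambda(\mc H_0)}\big)^{k+1}.
\]

To compare $\mc H_0$ with $\mc H$, sort the vertices of the environment by their neighborhood in the planted ridge. In both cases the class sizes are independent Poisson variables, and given these sizes the two laws agree. The means differ only for the $k$ classes of vertices with exactly $k-1$ neighbors in the ridge. There they are $\mu(1-p)$ and $\mu$, where $\mu\le c/p$. So the total variation distance between the laws of $\mc H_0$ and $\mc H$ is $O(p\sqrt\mu)=O(\sqrt p)$.

Combining this with \eqref{eq:count}, \eqref{eq:double} and Lemma \ref{lem:irregular} gives
\[
\E\dim Z(Y)\le F\big(\E\phi_{qc}(\lambda(\mc H))+O(\theta)\big)\le F\big(\Phi(qc)+O(\theta)\big),
\]
which proves the proposition.\qed

\subsection{Proof of Lemmas \ref{lem:stable} to \ref{lem:irregular}}

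\begin{proof}[Proof of Lemma \ref{lem:stable}]
Let $\mc N$ be the number of indices $j$ for which the states under $\Pi_j$ and $\Pi_{j+1}$ differ. After $L=\lceil p^{-k/(k+1)}\rceil$ changes, the state is either $\top$ or contains at least $L$ ridges. In the second case these ridges cover at least $L^{1/k}$ vertices, and pinning any one of them freezes $\tau$. Each later step does so with conditional probability at least
\[
1-(1-p)^{L^{1/k}}\ge\tfrac12p^{k/(k+1)}.
\]
No change occurs once $\tau$ is frozen, so $\E\mc N=O(p^{-k/(k+1)})$. Since $J$ is uniform and independent, the probability in question is at most $m(p/\theta)\E\mc N=O(m\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:remove}]
Write $x=x'+x''$, where $x'$ is the part of $x$ in $Y-U$. A ridge of $Y-U$ that occurs in $\partial x''$ lies in the neighborhood of a vertex of $U$. It is therefore equal to $\tau$ or meets $N(U)\setminus\tau$. The coefficient $\alpha$ of $\tau$ in $\partial x''$ comes from $\tau+u$ alone, so $\alpha\ne0$. Consequently, in $Y-U$ with the enlarged pin set, the restriction of $\partial x$ to $Y-U$ has class $\alpha[\tau]$.

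In case (a), this restriction consists of pinned ridges. So $\tau$ is frozen in $Y-U$ under the enlarged pin set, and by stability also under $\Pi$.

For (b), it remains to treat a ridge $\tau'$ of $Y-U$. Then $[\tau']=\alpha[\tau]$ under the enlarged pin set, so the state of $\tau$ is $\top$ or contains $\tau'$. By stability the same holds under $\Pi$, and then also in $Y$. As $\tau'$ is frozen in $Y$, so is $\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:irregular}]
Plant $\sigma$. Condition (R1) fails with probability $O(\theta)$, and (R2) fails with probability $O(p)$ by a first moment bound.

Now let $T'$ be any planted vertex set with prescribed internal edges, let $\tau'\subset T'$ be a ridge, and put $U=T'\setminus\tau'$. The neighborhoods outside $T'$ of the vertices of $U$ are independent $p$-random sets, independent of $Y-U$ and of $\Pi$. Extend them to $p$-random sets of all vertices of $Y-U$. Then $\Pi$ and its union with these sets are jointly distributed as $\Pi_J$ and $\Pi_{J+|U|}$. By monotonicity of the state and Lemma \ref{lem:stable}, the pair $(\tau',U)$ is unstable with probability $O(|U|\theta)$.

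Taking $T'=\sigma$ handles (R3). For (R4), we take a union bound over all sets $T'$ that consist of $\sigma$ and $m$ further vertices, each adjacent to all of some ridge of $\sigma$. The set $T$ is one of them. By Mecke's formula, the total probability is at most
\[
\sum_{m\ge1}\frac{((k+1)c)^m}{m!}\,km\,O\big((m+1)\theta\big)=O(\theta).\qedhere
\]
\end{proof}

\section{The birth threshold}\label{sec:4}

We now prove Theorem \ref{thm:birth}. The number of vertices is again $n$, and $k\ge2$. Section \ref{sec:4.1} states the lemmas, Section \ref{sec:4.2} deduces the theorem, and Section \ref{sec:4.3} proves the lemmas.

\subsection{Cores and sheets}\label{sec:4.1}

Let $\mc F$ be a family of $k$-simplices. The \emph{degree} of a ridge is the number of members of $\mc F$ that contain it. The \emph{incidence graph} joins each member of $\mc F$ to its $k+1$ ridges. We call $\mc F$ \emph{connected} if this graph is connected, and then $\rho(\mc F)$ denotes the cycle rank of the graph.

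A \emph{core} is a family without ridges of degree one. The simplices of any cycle form a core, and unions of cores are cores. Join two members of a core if they share a ridge of degree exactly two. The resulting classes are the \emph{sheets} of the core. In a cycle carried by the core, the coefficients along a sheet agree up to sign.

In the next three lemmas, $c=np^k$ lies in a compact subset of $(0,\infty)$.

\begin{lemma}[Small families]\label{lem:small}
There is $C_0=C_0(k)$ such that the following hold w.h.p.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every subgraph of $G_p$ with $v\le\log^4n$ vertices has at most $(k+\log^{-1/2}n)v$ edges.
\item Every connected family $\mc F$ in $X_p$ with at most $\log^4n$ vertices satisfies $\rho(\mc F)\le C_0(1+|\mc F|\log^{-1/2}n)$.
\end{enumerate}
\end{lemma}

Put $N=np^{k-1}=c/p$. For a $(k-2)$-simplex $\pi$, let $L_\pi$ be the graph induced on its common neighbors.

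\begin{lemma}[Links]\label{lem:links}
For $\e\in(0,1)$ there are $M_1,\eta_1>0$, and for $\zeta>0$ there is $\eta_2>0$, such that the following hold w.h.p.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In every $L_\pi$, each set of $v$ vertices with $M_1\le v\le\eta_1N$ spans at most $(1+\e)v$ edges.
\item In every $L_\pi$, each set of at most $\eta_2N$ vertices has total degree less than $\zeta N$.
\item Every nonempty subgraph of $G_p$ with minimum degree $d\ge\log^2n$ has at least $d/(8p)$ vertices.
\end{enumerate}
\end{lemma}

The following lemma is the central one. Its proof passes from links to the whole complex, in the spirit of the expansion arguments of \cite{EK}.

\begin{lemma}[Large sheets]\label{lem:sheet}
There are $M_0,\eta>0$ such that w.h.p.\ every connected core $\mc F$ in $X_p$ with $M_0<|\mc F|\le\eta F$ has a sheet with at least $\log^4n$ vertices.
\end{lemma}

Bounded cycles are described by a homological form of a lemma of Newman \cite{New}.

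\begin{lemma}[Sparse graphs]\label{lem:cross}
Suppose that every subgraph of a graph has at most $k$ times as many edges as vertices. Then the $k$th homology of its clique complex is spanned by copies of $\Diamond_k$.
\end{lemma}

Finally, a round of \emph{peeling} removes all $k$-simplices that have a ridge of degree one. Let $\mc K$ be the family of $k$-simplices of $X_p$ that are left after $r=\lceil(\log\log n)^2\rceil$ rounds, and let $\mc R$ be the set of their ridges. Then
\begin{equation}\label{eq:peel}
\mc S_p\subseteq\mc K,\qquad\dim Z(X_p)\ge|\mc K|-|\mc R|.
\end{equation}

\begin{lemma}[Peeling]\label{lem:peel}
Let $c\ge c_k$ be bounded. Then $|\mc K|$ and $|\mc R|$ have variance $o(F^2)$, and
\[
\frac{\E|\mc K|}F=\frac{c\,a(c)^{k+1}}{k+1}+O(\log^{-6}n),\qquad
\frac{\E|\mc R|}F=\psi\big(ca(c)^k\big)+O(\log^{-6}n).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:birth}}\label{sec:4.2}

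\begin{proof}[Proof of part \textup{(i)}]
Define $p_-<p$ by $np_-^k=c_k-\log^{-2}n$ and $np^k=c_k-\frac12\log^{-2}n$.

\smallskip\noindent\emph{The support has low density:}
Consider the clique complex with edge probability $p$ on $V_0\cup V_1$, where $V_0$ and $V_1$ are disjoint, $|V_0|=n-k-1$ and $|V_1|=\lfloor n/\log^3n\rfloor$. Its parameter is still below $c_k$. By Proposition \ref{prop:upper}, its cycle space has expected dimension $O(\theta F)$. For each $k$-simplex $\sigma\subseteq V_1$ that lies in a cycle on the vertex set $V_0\cup\sigma$, choose such a cycle. These cycles are linearly independent, since each has exactly one simplex inside $V_1$. By symmetry,
\[
\binom{|V_1|}{k+1}\binom n{k+1}^{-1}\E|\mc S_p|=O(\theta F).
\]
Thus $\E|\mc S_p|=o(F)$, and w.h.p.\ $|\mc S_p|\le\eta F$.

\smallskip\noindent\emph{Thinning:}
Start from the core $\mc F_0=\mc S_p$. As long as $\mc F_i$ has a connected component with more than $M_0$ members, use Lemma \ref{lem:sheet} to choose a sheet $\mc M_i$ of $\mc F_i$ with at least $\log^4n$ vertices. Let $\mc F_{i+1}$ be the largest core in $\mc F_i\setminus\mc M_i$. This construction depends only on $G_p$, and it stops after at most $n^{k+1}$ steps.

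Given $G_p$, its edges are absent from $G_{p_-}$ independently, with a probability of order $\log^{-2}n$. Each $\mc M_i$ has at least $\frac12\log^4n$ edges. By a union bound, w.h.p.\ each $\mc M_i$ contains a simplex that is absent from $X_{p_-}$.

A cycle of $X_{p_-}$ carried by $\mc F_i$ then vanishes on one member of $\mc M_i$, and hence on all of $\mc M_i$. It is therefore carried by $\mc F_{i+1}$. By induction, every cycle of $X_{p_-}$ is carried by the final core. Its restrictions to the components of that core are cycles with at most $M_0$ simplices. The same conclusion follows for every $X_s$ with $s\le p_-$.

\smallskip\noindent\emph{Bounded cycles:}
By Lemma \ref{lem:small}(a), w.h.p.\ all subgraphs of $G_p$ of any given bounded size have at most $k$ times as many edges as vertices. So Lemma \ref{lem:cross} proves the first assertion.

The graph of $\Diamond_k$ is connected and $2k$-regular. Two intersecting copies, or a copy with a non-isolated $k$-simplex, would violate the density bound. The copies are thus linearly independent in homology. The graph is strictly balanced and has $2^{k+1}(k+1)!$ automorphisms, so the number of copies has the stated Poisson limit \cite[Chapter 3]{JLR}.
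\end{proof}

\begin{proof}[Proof of part \textup{(ii)}]
By Lemma \ref{lem:peel} and \eqref{eq:Phi}, the quantity $(|\mc K|-|\mc R|)/F-\Phi(c)$ tends to $0$ in $L^1$. By \eqref{eq:peel} and Proposition \ref{prop:upper}, the difference $\dim Z(X_p)-|\mc K|+|\mc R|$ is nonnegative and has mean $o(F)$. The space of boundaries has expected dimension $O(pF)$. This gives the limit for $\dim H_k(X_p)$.

Put $h=\log^{-3}n$. Obtain $Y'$ from the $k$-skeleton of $X_p$ by deleting each $k$-simplex with probability $h^2$. Obtain $Y''$ from $Y'$ by deleting each $k$-simplex with probability $h$. Lemma \ref{lem:peel} and Proposition \ref{prop:upper} give
\[
h\,\E|\mc S(Y')|\ge\E\dim Z(Y')-\E\dim Z(Y'')\ge F\big(\Phi(c)-\Phi((1-h)c)-O(h^2)\big).
\]
Since $(1-h)c\ge c_k$, it follows from \eqref{eq:Phi} that
\[
\E|\mc S(Y')|\ge F\big(c\,\Phi'(c)-o(1)\big)=\E|\mc K|-o(F).
\]
But $\mc S(Y')\subseteq\mc S_p\subseteq\mc K$. This proves the limit for $|\mc S_p|$, and it also shows that
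\begin{equation}\label{eq:robust}
\E\big|\mc S_p\setminus\mc S(Y')\big|=o(F).
\end{equation}
Finally, only $O(pF)$ $k$-simplices are non-isolated in expectation. So w.h.p.\ some cycle contains an isolated simplex, and this cycle is not a boundary.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:small} to \ref{lem:peel}}\label{sec:4.3}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Put $\gamma=\log^{-1/2}n$. Part (a) fails with probability at most
\[
\sum_{1\le v\le\log^4n}\big(n(v^2p)^{k+\gamma}\big)^v=o(1),
\]
because $p^\gamma$ is smaller than every negative power of $\log n$.

For (b), list the members of $\mc F$ so that each one after the first shares a ridge with an earlier one. Order the $v$ vertices by first appearance. Each vertex $u$ after the first $k$ has $k+x_u$ earlier neighbors in $G_p$, where $x_u\ge0$. By (a),
\[
\sum_ux_u\le\gamma v+\binom{k+1}2.
\]
If $x_u=0$, at most one $k$-simplex has $u$ as its last vertex. By (a), the graph is $(2k+1)$-degenerate, so any $m$ of its vertices span $O(m)$ cliques of size $k$. If $x_u\ge1$, there are therefore $O(x_u)$ $k$-simplices with last vertex $u$. It follows that $|\mc F|\le v-k+O(1+\gamma v)$.

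Exactly $v-k$ members of the list introduce new vertices, and these do not increase the cycle rank of the incidence graph. Every other member increases it by at most $k$. Since $v\le|\mc F|+k$, part (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:links}]
With high probability every $L_\pi$ has at most $2N$ vertices. Given its vertex set, it is a random graph with edge probability $c/N$. There are at most $n^{k-1}$ choices of $\pi$, and $N$ has order $n^{1/k}$.

For given $\pi$ and $v\le\eta_1N$, with $\eta_1$ small, part (a)'s inequality fails with probability at most
\[
\binom{2N}v\Big(\frac{ecv}{2N}\Big)^{(1+\e)v}\le\big(C(v/N)^\e\big)^v.
\]
The sum over $M_1\le v\le\eta_1N$ is $o(n^{-k})$ if $M_1$ is large and $\eta_1$ is small. For given $\pi$, part (b) fails with probability at most $4^N(4ec\eta_2/\zeta)^{\zeta N/2}$, which is below $e^{-N}$ for small $\eta_2$. For (c), the probability that some $v<d/(8p)$ vertices span $dv/2$ edges is at most $n^v(evp/d)^{dv/2}\le(n2^{-d/2})^v$. Summing over $v$ and $d$ completes the proof.
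\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sheet}]
We work on the events of Lemmas \ref{lem:small} and \ref{lem:links}, with parameters chosen below. A connected core has at most $(k+1)|\mc F|/2$ ridges, so $\rho(\mc F)\ge(k-1)|\mc F|/2$. If it has at most $\log^4n$ vertices, then Lemma \ref{lem:small}(b) gives $|\mc F|\le M_0:=4C_0$.

So let $\mc F$ be a connected core with more than $\log^4n$ vertices, all of whose sheets have fewer than $\log^4n$ vertices. We show that $|\mc F|>\eta F$.

\smallskip\noindent\emph{Many ridges branch:}
Give each ridge $\tau$ of $\mc F$ the weight $w(\tau)=\deg\tau-2\ge0$. Let $\mc M$ be a sheet with $m$ ridges of degree two. Then
\[
m\le|\mc M|+\rho(\mc M)\le\tfrac54|\mc M|+C_0.
\]
The number of incidences between $\mc M$ and ridges of degree at least three is therefore $(k+1)|\mc M|-2m\ge\frac12|\mc M|-2C_0$. This number is also at least $1$, because $\mc F$ is connected and $\mc M\ne\mc F$. Hence it is at least $|\mc M|/(4C_0+2)$. Since $w(\tau)\ge\frac13\deg\tau$ when $\deg\tau\ge3$, summing over the sheets gives
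\begin{equation}\label{eq:weight}
\sum_\tau w(\tau)\ge\delta|\mc F|,\qquad\delta=\frac1{12C_0+6}.
\end{equation}

Fix $\e=\delta/(k+1)^2$, and take $M_1$ and $\eta_1$ from Lemma \ref{lem:links}. For a $(k-2)$-simplex $\pi$ contained in a member of $\mc F$, let $\mc F_\pi\subseteq L_\pi$ be the graph formed by the edges $xy$ with $\pi+x+y\in\mc F$. It has minimum degree at least two. Writing $v_\pi$ and $e_\pi$ for its numbers of vertices and edges, we have
\begin{equation}\label{eq:linkweight}
\sum_{\tau\supset\pi}w(\tau)=2(e_\pi-v_\pi),\qquad\sum_\pi e_\pi=\binom{k+1}2|\mc F|.
\end{equation}

\smallskip\noindent\emph{Few link components are small:}
Call a component of some $\mc F_\pi$ \emph{small} if it has fewer than $M_1$ vertices. Viewed as a subfamily of $\mc F$, a small component is connected, has bounded size, and has a cycle in its incidence graph. Each member of $\mc F$ belongs to at most $\binom{k+1}2$ small components. So we can select a fixed positive fraction of the small components that are pairwise disjoint as subfamilies.

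Cut a depth-first traversal of a spanning tree of the incidence graph into consecutive pieces. This covers $\mc F$ by $O(|\mc F|/\log n)$ connected subfamilies of size at most $\log n$. One such piece, together with the selected components that it meets, forms a connected family of size $O(\log n)$. The cycle rank of this family is at least the number of those components. By Lemma \ref{lem:small}(b), that number is $O(\sqrt{\log n})$. Hence, if $\kappa_\pi$ is the number of edges in the small components of $\mc F_\pi$, then $\sum_\pi\kappa_\pi=o(|\mc F|)$.

\smallskip\noindent\emph{A subfamily with large degrees:}
Give $\pi$ the budget $b_\pi=2\e e_\pi+2\kappa_\pi$. By \eqref{eq:linkweight} and the choice of $\e$, we have $\sum_\pi b_\pi<\delta|\mc F|$ for large $n$.

Start with the set $\mc T$ of all ridges of $\mc F$. Whenever some $\pi$ lies in members of $\mc T$ whose total weight is at most $b_\pi$, remove these members. Each $\pi$ is used at most once, so by \eqref{eq:weight} the process ends with $\mc T\ne\emptyset$.

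Let $\pi$ lie in a member of the final set $\mc T$. The members containing $\pi$ have total weight above $b_\pi$, and so $2(e_\pi-v_\pi)>b_\pi$. If $v_\pi\le\eta_1N$, then Lemma \ref{lem:links}(a), applied to each component that is not small, would give the opposite inequality. Hence $e_\pi\ge v_\pi>\eta_1N$ and $b_\pi\ge2\e\eta_1N$. By Lemma \ref{lem:links}(b) with $\zeta=2\e\eta_1$, the simplex $\pi$ lies in at least $\eta_2N$ members of $\mc T$.

\smallskip\noindent\emph{Large degrees force positive density:}
Let $\mc T_j$ be the family of $j$-element subsets of members of $\mc T$. For $0\le j<k$, let $d_j$ be the least number of members of $\mc T_{j+1}$ that contain a given member of $\mc T_j$. We have shown that $d_{k-1}\ge\eta_2np^{k-1}$.

For $\mu\in\mc T_{j-1}$, consider the graph with vertex set $\{x\notin\mu:\mu+x\in\mc T_j\}$ and with the edges $xy$ such that $\mu+x+y\in\mc T_{j+1}$. It is a subgraph of $G_p$ with minimum degree at least $d_j$. By downward induction, Lemma \ref{lem:links}(c) gives $d_{j-1}\ge d_j/(8p)$. Thus $d_j\ge8^{-k}\eta_2np^j$ for all $j$, and
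\[
(k+1)|\mc F|\ge|\mc T|\ge\frac{d_0\cdots d_{k-1}}{k!}\ge(8^{-k}\eta_2)^kF.
\]
The lemma holds with any $\eta<(8^{-k}\eta_2)^k/(k+1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cross}]
If the link of a vertex $v$ in a complex $Y$ has $\tilde H_{j-1}=0$, then $\tilde H_j(Y-v)\to\tilde H_j(Y)$ is onto.

Recall that a clique complex with $\tilde H_j\ne0$ has at least $2j+2$ vertices, with equality only for $\Diamond_j$; compare \cite{K09,New}. Indeed, in a minimal induced subcomplex with $\tilde H_j\ne0$, all links have $\tilde H_{j-1}\ne0$. By induction, all degrees are at least $2j$. Each vertex also has a non-neighbor, since a cone is acyclic. The statement follows.

In the given complex, keep deleting vertices whose current link has $\tilde H_{k-1}=0$. In what remains, all degrees are at least $2k$. By the density assumption they equal $2k$, and so all links are copies of $\Diamond_{k-1}$.

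Let $x$ be a neighbor of a remaining vertex $v$, and let $v'$ be opposite to $v$ in the link of $x$. Then $v'$ is adjacent to every neighbor of $v$, except possibly the one opposite to $x$ in the link of $v$. As $k\ge2$, the vertices $v$ and $x$ have a common neighbor. Its link shows that there is no exception. Hence each remaining component is a copy of $\Diamond_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:peel}]
Condition on a given $k$-simplex or ridge being present. Explore its surroundings for $r+1$ generations, revealing for one ridge at a time its common neighbors among the unseen vertices.

Suppose that at most $m$ vertices have been seen. An unseen vertex is known only to have failed $O(m)$ earlier queries. So the unseen vertices pass the next query independently, with probability $p^k(1+O(mp))$. By Harris's inequality, two seen vertices not yet known to be adjacent are adjacent with conditional probability at most $p$. Up to an error probability $O(m^2p)$, the exploration therefore agrees with the tree in which each ridge has a Poisson($c$) number of child simplices, each with one new vertex. The first $r+1$ generations of this tree have expected size $n^{o(1)}$. Taking $m=p^{-1/3}$ gives a total error $O(p^{1/4})$.

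In the tree, call every ridge $0$-supported. Call a ridge $(j+1)$-supported if it has a child whose other $k$ ridges are $j$-supported. A ridge is $j$-supported with the probability $a_j$ from \eqref{eq:iter}. By induction, a root simplex survives $r$ rounds exactly if all its ridges are $r$-supported, which has probability $a_r^{k+1}$. Likewise, a root ridge belongs to $\mc R$ with a probability between $\psi(ca_r^k)$ and $\psi(ca_{r-1}^k)$. The geometric convergence of \eqref{eq:iter} gives the two means.

The same exploration from two disjoint roots gives two independent trees. The expected number of intersecting pairs of roots is $o(F^2)$, since $n^jp^{\binom j2}\to\infty$ for $1\le j\le k+1$. This proves the variance bounds.
\end{proof}

\section{Convergence of the large lifetimes}\label{sec:5}

In this section $k\ge1$ and the coefficients are rational. We parametrize birthtimes and deathtimes by
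\[
s_y=p_*\Big(1+\frac y{\log n}\Big),\qquad nt_z^{k+1}=\log\nu_n+z.
\]
Let $m(y)=0$ for $y<0$. For $y\ge0$, let $m(y)=2y^2$ if $k=1$ and $m(y)=1$ if $k\ge2$. With $\kappa=(k+1)^2/2$, in both cases
\begin{equation}\label{eq:norm}
\int_{[0,\infty)}e^{-\kappa y}\,\dd m(y)=1.
\end{equation}

\subsection{Births and deaths}

Call a tuple of simplices in $\mc S_p$ \emph{dependent} if their coefficients, viewed as linear functionals on $Z(X_p)$, are linearly dependent.

\begin{lemma}[Births]\label{lem:births}
For fixed $y>0$ and $j\ge1$, the first two statements below hold in probability.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\mc S_{s_y}|/\nu_n\to m(y)$.
\item The proportion of dependent $j$-tuples in $\mc S_{s_y}$ tends to $0$.
\item Uniformly in $4\le y\le2\log n$, we have $\E|\mc S_{s_y}|=O(y^2\nu_n)$.
\end{enumerate}
\end{lemma}

In the next two lemmas $\e>0$ is fixed, and the estimates are uniform over times $s,t$ with
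\begin{equation}\label{eq:range}
\e\le ns^k\le1/\e,\qquad\e\log n\le D:=nt^{k+1}\le\e^{-1}\log n.
\end{equation}
Let $\P_s$ be the conditional probability given the filtration up to time $s$. Call $G_s$ \emph{typical} if, for $1\le i\le k$, every set of $i$ vertices has at most $ns^i\log^2n$ common neighbors. By Chernoff's bound, this fails with probability $O(1/n)$.

\begin{lemma}[Isolated simplices]\label{lem:isolated}
Let $G_s$ be typical and let $j$ be fixed. Let $\sigma_1,\dots,\sigma_j$ be distinct isolated $k$-simplices of $X_s$, and let the times $u_1,\dots,u_j$ satisfy the condition on $t$ in \eqref{eq:range}. Then
\[
\P_s\big(\sigma_i\text{ is isolated in }X_{u_i}\text{ for all }i\big)=(1+o(1))\exp\Big(-\sum_inu_i^{k+1}\Big).
\]
\end{lemma}

The proof of the next lemma follows the use of Garland's method in \cite{K14,KP,HKP}. We remove the simplices of low degree in order to reach all times in \eqref{eq:range}.

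\begin{lemma}[Deaths]\label{lem:deaths}
Let $\mc F$ be a family of $k$-simplices of $X_s$ that is determined by $G_s$. Outside an event of probability $O(1/n)+\E[1\wedge|\mc F|e^{-3D/2}]$, a cycle carried by $\mc F$ is a boundary in $X_t$ if and only if it vanishes on all isolated simplices of $X_t$.
\end{lemma}

Together, these two lemmas give
\begin{equation}\label{eq:survive}
\P\big(\text{some cycle carried by }\mc F\text{ is not a boundary in }X_t\big)\le O(1/n)+3\,\E\big[1\wedge|\mc F|e^{-D}\big].
\end{equation}

\subsection{Proof of Theorem \ref{thm:poisson}}

Fix $x\in\R$ and put $\ell=t_x/p_*$. Call a bar \emph{long} if $d/b>\ell$, that is, if $\Psi_n(d/b)>x$. We first show that long bars are born close to $p_*$, and then find their limit law.

\smallskip\noindent\emph{Early births:}
Fix $y<0$. We claim that w.h.p.\ no long bar is born by time $s_y$. Let $\e>0$ be small and put $s^\e=(\e/n)^{1/k}$.

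Suppose that $k\ge2$. Theorem \ref{thm:birth}(i) applies up to time $s_y$. So a bar is born by time $s^\e$ with probability at most $O(\e^{2k+2})+o(1)$, by the first moment of the number of cross-polytopes. A long bar born in $(s^\e,s_y]$ forces $\beta(s_y,\ell s^\e)>0$, and $n(\ell s^\e)^{k+1}$ has order $\log n$. Apply \eqref{eq:survive} to the family of $k$-simplices in the cross-polytopes of $X_{s_y}$. This family has bounded expected size, and w.h.p.\ its cycles span $H_k(X_{s_y})$. So $\beta(s_y,\ell s^\e)=0$ w.h.p.

Suppose that $k=1$. The graph $G_{s^\e}$ has a cycle with probability $O(\e^3)$. The set $\mc S_{0.9/n}$ has bounded expected size, so \eqref{eq:survive} excludes long bars born in $(s^\e,0.9/n]$. Finally, \ref{T4} and monotonicity give $|\mc S_{1/n}|\le n^{3/4}$ w.h.p., while $n(0.9\ell/n)^2\sim0.81\log n$. So \eqref{eq:survive} also excludes long bars born in $(0.9/n,1/n]$.

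In both cases the claim follows by letting $\e\to0$.

\smallskip\noindent\emph{Late births:}
For an integer $j$ with $4\le j\le\log n$, a long bar born in $(s_j,s_{j+1}]$ forces $\beta(s_{j+1},\ell s_j)>0$. For large $n$,
\[
n(\ell s_j)^{k+1}=\Big(1+\frac j{\log n}\Big)^{k+1}(\log\nu_n+x)\ge\log\nu_n+x+j.
\]
By \eqref{eq:survive} and Lemma \ref{lem:births}(c), such a bar exists with probability $O(1/n+j^2e^{-j})$.

A long bar born after $2p_*$ contains one of the times $2p_*\ell^i\le1$ with $i\ge1$. There are boundedly many such times, because $\ell$ grows at least like a power of $n$. All of them satisfy the hypothesis of \ref{T1}, since $2^k(k+1)>k+2$. So w.h.p.\ no such bar exists. Altogether, for each integer $L\ge4$,
\begin{equation}\label{eq:late}
\limsup_{n\to\infty}\P(\text{a long bar is born after }s_L)=O\Big(\sum_{j\ge L}j^2e^{-j}\Big).
\end{equation}

\smallskip\noindent\emph{The critical window:}
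For $y>0$ and $z\in\R$, let $I(y,z)$ be the number of members of $\mc S_{s_y}$ that are isolated in $X_{t_z}$. Consider finitely many pairs $(y,z)$, and condition on the filtration up to the largest of the times $s_y$. The expected number of $k$-simplices that are already non-isolated at that time is $o(\nu_n)$. By Lemmas \ref{lem:births}(a) and \ref{lem:isolated}, all joint conditional factorial moments converge in probability to those of a Poisson point process. Thus the finite-dimensional distributions of $I$ converge to those of
\[
(y,z)\longmapsto\zeta\big((-\infty,y]\times(z,\infty]\big),
\]
where $\zeta$ is a Poisson point process with intensity measure $\dd m(y)\,e^{-z}\dd z$.

By Lemma \ref{lem:deaths} with $\mc F=\mc S_{s_y}$, w.h.p.\ $\beta(s_y,t_z)$ is the rank of the $I(y,z)$ coefficient functionals on $Z(X_{s_y})$. By Lemmas \ref{lem:births}(b) and \ref{lem:isolated}, the conditional expected number of dependent $j$-tuples among these simplices tends to $0$ in probability, for each $j$. Since $I(y,z)$ is tight, it follows that $\beta(s_y,t_z)=I(y,z)$ w.h.p. For $y<0$, the claim on early births, applied with $x=z$, gives $\beta(s_y,t_z)=0$ w.h.p.

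Hence the bars $[s_y,t_z)$, recorded as points $(y,z)$, converge in distribution to $\zeta$ on $(-1,L]\times(-\infty,\infty]$. Uniformly for bounded $y$ and $z$,
\[
\Psi_n(t_z/s_y)=(\log\nu_n+z)\Big(1+\frac y{\log n}\Big)^{-(k+1)}-\log\nu_n=z-\kappa y+o(1).
\]
The contribution to $\xi_n$ of the bars born in $(s_{-1},s_L]$ therefore converges to a Poisson point process with intensity function
\[
x\longmapsto e^{-x}\int_{[0,L]}e^{-\kappa y}\,\dd m(y).
\]
Letting $L\to\infty$, and using \eqref{eq:norm}, \eqref{eq:late} and the claim on early births, completes the proof.\qed

\subsection{Proof of Lemmas \ref{lem:births} to \ref{lem:deaths}}

\begin{proof}[Proof of Lemma \ref{lem:births}]
For $k\ge2$, part (a) is Theorem \ref{thm:birth}(ii). Part (c) holds because the expected number of all $k$-simplices is $O(\nu_n)$.

For $k=1$, put $\e=y/\log n$. The support lies in the $2$-core, so \ref{T4} gives the upper bound in (a). For the lower bound, fix a small $\delta>0$ and delete each edge with probability $\delta\e$. By \ref{T4}, the dimension of the cycle space drops w.h.p.\ by $(2\delta+O(\delta^2))\e^3n$. The drop is at most the number of deleted edges of $\mc S_{s_y}$, which is conditionally binomial with mean $\delta\e|\mc S_{s_y}|$. Letting $\delta\to0$ gives (a).

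For (c) with $k=1$, put $L=\lceil\e^{-2}\rceil$. The expected number of edges on cycles of length at most $2L+1$ is at most $(2L+1)e^{\e(2L+1)}=O(n^{1/2}\log^2n)$, since $y\ge4$. Every other edge of the support has vertex-disjoint paths of length $L$ starting at its two ends. Comparison with a branching process shows that one such path exists with probability $O(\e+L^{-1/2})=O(\e)$. By the van den Berg--Kesten inequality, both exist with probability $O(\e^2)$. This proves (c).

For (b), delete each $k$-simplex with probability $\log^{-6}n$. In probability, only a fraction $o(1)$ of $\mc S_{s_y}$ leaves the support. This follows from \eqref{eq:robust} for $k\ge2$, and for $k=1$ from (a) applied at $y$ and at slightly smaller values. With high probability the deleted set contains at least $j-1$ members of $\mc S_{s_y}$. Choose $j-1$ of them uniformly, and choose one more simplex uniformly from $\mc S_{s_y}$. If its coefficient functional lies in the span of the other $j-1$ functionals, then it has left the support. This event therefore has probability $o(1)$, and (b) follows by symmetry.
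\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:isolated}]
Under $\P_s$, the missing edges appear independently, each by time $t$ with probability $t'=(t-s)/(1-s)=t(1+O(s/t))$. Note that $s/t$ is at most a negative power of $n$. Let $\sigma$ be a $k$-simplex, and consider the vertices that have between $1$ and $k$ neighbors in $\sigma$ at time $s$. The expected number of them that become common neighbors of $\sigma$ by time $t$ is
\begin{equation}\label{eq:partial}
O(\log^2n)\sum_{i=1}^kns^it^{k+1-i}=O\big((s/t)\log^3n\big)=o(1).
\end{equation}

Put $A=\sigma_1\cup\dots\cup\sigma_j$ and $t=\max_iu_i$. The vertices outside $A$ act independently of each other and of the edges inside $A$. With probability $1-O(t)$, no new edge appears inside $A$. There are $O(ns\log^2n)$ outside vertices with a neighbor in $A$ at time $s$. By this bound and \eqref{eq:partial}, with probability $1-o(1)$ none of them becomes a common neighbor of any $\sigma_i$.

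Two distinct simplices $\sigma_i$ have at least $k+2$ vertices together. So each remaining outside vertex becomes a common neighbor of some $\sigma_i$, by the corresponding time $u_i$, with probability $(1+O(t+s/t))\sum_iu_i^{k+1}$. Multiplying the complementary probabilities gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:deaths}]
A boundary vanishes on isolated simplices, so only the converse needs proof. Call a set of $k+1$ vertices \emph{poor} if it has fewer than $D^{3/4}$ common neighbors in $G_t$, and \emph{rich} otherwise.

Consider $j$ distinct such sets inside a set $A$ of bounded size. The number of vertices outside $A$ that are common neighbors of at least one of them dominates a binomial variable with mean $(j+o(1))D$. This also holds under $\P_s$, and conditionally on the edges inside $A$. By Chernoff's bound, in each case
\begin{equation}\label{eq:poor}
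\text{the probability that all }j\text{ sets are poor is at most }e^{-(j-o(1))D}.
\end{equation}

\smallskip\noindent\emph{Cycles on rich simplices:}
Say that a $(k+1)$-simplex $\sigma+v$ is \emph{spoiled} for $\sigma$ if it has a poor $k$-face other than $\sigma$. By \eqref{eq:poor}, the probability that some $k$-simplex of $X_t$ lies in $K$ simplices spoiled for it is at most
\[
n^{k+1}\big((k+1)D\big)^Ke^{-(K-o(1))D}.
\]
This is $O(1/n)$ for a large constant $K$. We assume that it does not happen.

Let $Y$ be the pure complex generated by the $(k+1)$-simplices of $X_t$ whose $k$-faces are all rich. It contains every rich $k$-simplex of $X_t$. The link in $Y$ of a ridge $\tau$ has minimum degree at least $D^{3/4}-K$. It is obtained from the graph on the common neighbors of $\tau$ by passing to an induced subgraph and then deleting at most $K$ edges at each vertex.

With probability $1-O(1/n)$, every ridge has between $nt^k/2$ and $2nt^k$ common neighbors, a number that grows at least like a power of $n$. Apply \ref{T3} with large $r$ and take a union bound over $\tau$. With probability $1-O(1/n)$, the adjacency matrix $A_\tau$ of each link of a ridge in $Y$ then satisfies
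\[
f^\top A_\tau f\le(C\sqrt D+K)\|f\|^2\qquad\text{whenever }\sum_vf(v)=0.
\]
By the Courant--Fischer principle, the second eigenvalue of the normalized adjacency matrix is at most $(C\sqrt D+K)/(D^{3/4}-K)=o(1)$. In particular the link is connected, and \ref{T2} gives $H_k(Y;\Q)=0$. So every cycle of $X_t$ that uses only rich simplices is a boundary.

\smallskip\noindent\emph{Removing poor simplices:}
Let $G_s$ be typical. By \eqref{eq:partial} and typicality, a member $\sigma$ of $\mc F$ has $O(\log^2n)$ common neighbors in $G_t$ in conditional expectation. By \eqref{eq:poor} with $j=2$, the conditional expected number of pairs $(\sigma,v)$ with $\sigma\in\mc F$ poor and $\sigma+v$ spoiled for $\sigma$ is at most
\[
|\mc F|\,O(\log^2n)\,e^{-(2-o(1))D}\le|\mc F|e^{-3D/2}.
\]
Suppose that there is no such pair, and let a cycle carried by $\mc F$ vanish on the isolated simplices of $X_t$. Each of its poor simplices lies in a $(k+1)$-simplex whose other $k$-faces are rich. Subtracting suitable multiples of the boundaries of these $(k+1)$-simplices leaves a cycle on rich simplices, which is a boundary.
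\end{proof}

\section{Examples}\label{sec:6}

\begin{example}[\emph{``Low degrees''}]
For loops, Corollary \ref{cor:gumbel} says that $M_{1,n}^2/n-\log n+2\log\log n$ converges to the standard Gumbel law. For cavities, $c_2\approx2.754$ and $a(c_2)\approx0.883$. At the threshold, the fraction of triangles that lie in a cycle jumps from $0$ to about $69\%$, and $M_{2,n}$ is asymptotic to a constant close to $0.690$ times $n^{1/6}(\log n)^{1/3}$. For $k=3$ we have $c_3\approx3.907$, and the limit in Corollary \ref{cor:gumbel} is about $0.755$.
\end{example}

\begin{example}[\emph{``A rank test''}]
Given pairwise dissimilarities, label each edge by its rank divided by $\binom n2$, as in \cite{GPCI}. Suppose that the dissimilarities are independent with a common continuous law, which need not be known. The resulting filtration is a time change of $(X_p)$. By Chernoff's bound, w.h.p.\ this time change multiplies all times $p\ge1/(n\log n)$ by $1+O(n^{-1/3})$, and w.h.p.\ no cycle exists earlier. So Theorem \ref{thm:poisson} holds for the rank filtration. Rejecting the null hypothesis when
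\[
\Psi_n(M_{k,n})>-\log\log\frac1{1-\alpha}
\]
is therefore a test of asymptotic level $\alpha$ that needs no simulation.
\end{example}

\begin{example}[\emph{``High-dimensional data''}]
Take $n$ independent standard Gaussian vectors in $\R^d$ and rank the pairs by their inner products. If $d/n^3\to\infty$, the array of these inner products is asymptotically equal, in total variation, to an array of independent, identically distributed Gaussian variables \cite{BDER}. Hence Theorem \ref{thm:poisson} and the test above apply to this point cloud in every degree.
\end{example}

\begin{thebibliography}{99}
\bibitem{AK} A. Ababneh and M. Kahle. Maximal persistence in random clique complexes. arXiv:2209.05713, 2022.
\bibitem{AL} L. Aronshtam and N. Linial. When does the top homology of a random simplicial complex vanish? \emph{Random Structures Algorithms}, 46, 2015.
\bibitem{ALLM} L. Aronshtam, N. Linial, T. \L uczak, and R. Meshulam. Collapsibility and vanishing of top homology in random simplicial complexes. \emph{Discrete Comput. Geom.}, 49, 2013.
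\bibitem{ACGM} P. Ayre, A. Coja-Oghlan, P. Gao, and N. M\"uller. The satisfiability threshold for random linear equations. \emph{Combinatorica}, 40, 2020.
\bibitem{BaSw} W. Ballmann and J. \'Swi\k{a}tkowski. On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes. \emph{Geom. Funct. Anal.}, 7, 1997.
\bibitem{BKS} O. Bobrowski, M. Kahle, and P. Skraba. Maximally persistent cycles in random geometric complexes. \emph{Ann. Appl. Probab.}, 27, 2017.
\bibitem{BS26} O. Bobrowski and P. Skraba. A universal law of large numbers for extreme cycles in random \v Cech complexes. arXiv:2609.19474, 2026.
\bibitem{BDER} S. Bubeck, J. Ding, R. Eldan, and M. Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms}, 49, 2016.
\bibitem{CH} N. Chenavier and C. Hirsch. Extremal lifetimes of persistent cycles. \emph{Extremes}, 25, 2022.
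\bibitem{CEGHR} A. Coja-Oghlan, A. A. Erg\"ur, P. Gao, S. Hetterich, and M. Rolvien. The rank of sparse random matrices. \emph{Random Structures Algorithms}, 62, 2023.
\bibitem{EK} S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{Proc. 48th ACM Symposium on Theory of Computing}, 2016.
\bibitem{Gar} H. Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.}, 97, 1973.
\bibitem{GPCI} C. Giusti, E. Pastalkova, C. Curto, and V. Itskov. Clique topology reveals intrinsic geometric structure in neural correlations. \emph{Proc. Natl. Acad. Sci. USA}, 112, 2015.
\bibitem{HK} M. Hino and S. Kanazawa. Limit theorems for persistent homology of multiparameter complex processes. arXiv:2610.12197, 2026.
\bibitem{HLO} C. Hirsch, N. N. Lundbye, and M. Otto. Poisson approximation of large-lifetime cycles. arXiv:2412.17482, 2024.
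\bibitem{HKP} C. Hoffman, M. Kahle, and E. Paquette. Spectral gaps of random graphs and applications. \emph{Int. Math. Res. Not.}, 2021.
\bibitem{JLR} S. Janson, T. \L uczak, and A. Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.
\bibitem{K09} M. Kahle. Topology of random clique complexes. \emph{Discrete Math.}, 309, 2009.
\bibitem{K14} M. Kahle. Sharp vanishing thresholds for cohomology of random flag complexes. \emph{Ann. of Math.}, 179, 2014.
\bibitem{KP} M. Kahle and B. Pittel. Inside the critical window for cohomology of random $k$-complexes. \emph{Random Structures Algorithms}, 48, 2016.
\bibitem{Kan} S. Kanazawa. Law of large numbers for Betti numbers of homogeneous and spatially independent random simplicial complexes. \emph{Random Structures Algorithms}, 60, 2022.
\bibitem{LR} J. Lei and A. Rinaldo. Consistency of spectral clustering in stochastic block models. \emph{Ann. Statist.}, 43, 2015.
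\bibitem{LP} N. Linial and Y. Peled. On the phase transition in random simplicial complexes. \emph{Ann. of Math.}, 184, 2016.
\bibitem{Luc} T. \L uczak. Cycles in a random graph near the critical point. \emph{Random Structures Algorithms}, 2, 1991.
\bibitem{New} A. Newman. One-sided sharp thresholds for homology of random flag complexes. arXiv:2108.04299, 2021.
\end{thebibliography}

\end{document}
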